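# An adiabatic theorem for the disordered Fermi sea

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fermi projection of a slowly driven Anderson Hamiltonian follows the instantaneous Fermi projection of the same density. The system is infinite, the driving is extensive and of fixed size, and neither a gap nor any regularity of the projection is assumed. The theorem holds at every density in dimension one, at every density in all dimensions at strong disorder, and whenever the spectrum near the Fermi level is continuous. We also show that on the continuous spectrum the only covariant conserved quantities are functions of the energy. Finally, we rule out ballistic transport on $\mathbb Z^d$ in every dimension and at every nonzero disorder.

## 1. Introduction

### 1.1 Previous results

Kato's adiabatic theorem [Ka] requires a spectral gap. Avron–Elgart [AE] and Bornemann [Bo] removed the gap for an eigenvalue with a smooth eigenprojection. Teufel [Te], Avron–Fraas–Graf–Grech [AFGG] and Schmid [Sch] extended this result, the last to non-semisimple eigenvalues of general generators. All these theorems assume a differentiable eigenprojection. The ground-state theorems for extended systems [BDF, HT] assume a gap, at least in the bulk.

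A disordered Fermi sea has no gap, and its projection is not differentiable in general. Avron–Howland–Simon [AHS] treated dense point spectrum under finite-rank driving. For extensive driving, the strongest result I know is the local adiabatic theorem of De Roeck–Elgart–Fraas [DEF]. It assumes a mobility gap, and the driving strength $\beta$ tends to zero together with the rate $\varepsilon$; in their application, $\varepsilon=e^{-\beta^{-p}}$. They identify hybridization of eigenfunctions on all scales as the obstacle to a spectral flow. I know of no earlier adiabatic theorem for the gapless disordered Fermi sea as $\varepsilon\to0$ along a fixed extensive path, in either the localized or the delocalized phase.

### 1.2 Setting

Let $\Gamma$ be a countable group with identity $o$, and write $\delta=\delta_o\in\ell^2(\Gamma)$. The sites carry i.i.d. random variables. Let $\mathcal M$ be the von Neumann algebra of essentially bounded random operators that are covariant under left translations. Its trace per site and the associated norm are
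$$\tau(A)=\mathbb E\langle\delta,A\delta\rangle,\qquad \|A\|_2=\tau(A^*A)^{1/2}.$$

For $s\in[0,1]$ consider
$$H(s)=H_0(s)+V(s),\qquad V_x(s)=\lambda(s)\omega_x+\sigma(s)\tilde\omega_x .$$
We assume the following.

- $H_0$ is a norm-$C^1$ path of bounded, deterministic, translation-invariant self-adjoint operators.
- The real functions $\lambda,\sigma$ are $C^1$, and $\lambda$ has no zero.
- The $\omega_x$ are i.i.d. with a bounded, compactly supported density. The $\tilde\omega_x$ are bounded, i.i.d. and independent of $\omega$.

We call $H$ a *lattice path* if $\Gamma=\mathbb Z^d$ and $H_0(s)=\theta(s)\Delta$, where $\Delta$ is the adjacency operator, $\theta,\lambda,\sigma$ are polynomials, and $\theta$ has no zero in $[0,1]$.

Let $U_\varepsilon(s,s')$ be the propagator of $i\varepsilon\partial_s\psi=H(s)\psi$, and put $U_\varepsilon(s)=U_\varepsilon(s,0)$. Define
$$N(s,E)=\tau\big(1_{(-\infty,E]}(H(s))\big),\qquad P_\nu(s)=1_{[0,\nu]}\big(N(s,H(s))\big).$$
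By Wegner's estimate, $n=\partial_EN$ is bounded. Hence $N(s,H(s))$ is uniformly distributed on $[0,1]$ under $\tau$, and $P_\nu(s)$ is the Fermi projection of density $\nu$.

For a lattice path, let $H_\Lambda$ be the restriction to $\Lambda\subset\mathbb Z^d$ and let $G_\Lambda=(H_\Lambda-z)^{-1}$. The *localized region* $\mathcal O$ consists of the $(s,E)\in(0,1)\times\mathbb R$ for which there are $p\in(0,1)$ and $C,c>0$ with
$$\mathbb E|G_\Lambda(x,y;s',z)|^p\le Ce^{-c\,d_\Lambda(x,y)}.\tag{1}$$
This is required for all $(s',z)$ near $(s,E)$ with $\operatorname{Im}z>0$, and for $\Lambda$ any box or $\mathbb Z^d$. Here
$$d_\Lambda(x,y)=\min\{|x-y|,\ \operatorname{dist}(x,\partial\Lambda)+\operatorname{dist}(y,\partial\Lambda)\}.$$
This is the usual fractional-moment regime [ASFH, Theorems 1.2–1.3]. For other paths, put $\mathcal O=\emptyset$.

### 1.3 Results

**Theorem 1.** Let $I\subset(0,1)$ be an open interval. Suppose that for a.e. $s$, almost surely, every eigenvalue $E$ of $H(s)$ with $N(s,E)\in I$ satisfies $(s,E)\in\mathcal O$. Then for every $\nu\in I$,
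$$\lim_{\varepsilon\to0}\ \sup_{0\le s\le1}\big\|U_\varepsilon(s)P_\nu(0)U_\varepsilon(s)^*-P_\nu(s)\big\|_2=0.\tag{2}$$

Half the square of this norm is the density of particles excited above the Fermi level. In particular, (2) holds in the following cases.

1. **Every lattice path in $d=1$, at every density.** Here (1) holds at all energies [AW, Ch. 12; ASFH].
2. **Every lattice path with $\min|\lambda/\theta|$ large, in any dimension and at every density** [ASFH].
3. **Every path, on any group, with no point spectrum at densities in $I$.** By Klein [Kl], this includes regular trees at weak disorder, for any $I$ with closure in $(0,1)$. It also covers any region of continuous spectrum on $\mathbb Z^d$. See [JL2] for a discussion of a recent OpenAI preprint on $d\ge3$; nothing below depends on that preprint.

The only spectrum not covered is point spectrum outside $\mathcal O$, which is not expected to occur for lattice paths. I do not prove its absence, and I obtain no rate of convergence.

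Both disorder and hopping are needed. Without disorder, momentum is conserved, so the state cannot follow a Fermi surface that changes shape. Without hopping, site occupations are conserved, so the state cannot follow an interpolation between two independent potentials.

In the next two theorems, $H=H_0+V$ is fixed, with $H_0$ bounded, self-adjoint and translation invariant. The potential $V_x$ is any fixed real function of the variable at $x$ whose law is absolutely continuous. It may be unbounded. Let $P_c$ be the projection onto the continuous subspace of $H$.

**Theorem 2.** Let $B\in\mathcal M$ commute with $H$.

(a) Almost surely, $B\delta=b_\omega(H)\delta$ for a bounded function $b_\omega$.

(b) There is a deterministic bounded function $b$ with $BP_c=b(H)P_c$.

**Theorem 3.** Let $\Gamma=\mathbb Z^d$, and let $H_0$ be real and of finite range. Then
$$\lim_{t\to\infty}t^{-2}\,\mathbb E\sum_x|x|^2\,|\langle\delta_x,e^{-itH}\delta\rangle|^2=0 .$$
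Equivalently, the velocity operator is orthogonal to the kernel of the Liouvillian. Thus the Drude weight vanishes.

Simon [Si1] proved absence of ballistic motion assuming pure point spectrum. Klein and Müller [KM, §2] proved that the Drude weight vanishes in the localized region, and stated the general case as an open question.

The proof of Theorem 1 uses two mechanisms. On the continuous spectrum it uses Theorem 2. In $\mathcal O$, we show that the quantum evolution converges to a walk on a Poisson system of levels, and that this walk has a deterministic drift in energy. The underlying picture of successive Landau–Zener transitions comes from physics [Wi, LCKS].

## 2. Conserved quantities

In this section $\omega$ denotes the whole configuration, and $\hat\omega$ its restriction to $\Gamma\setminus\{o\}$. Let $G=G(z)=(H-z)^{-1}$, let $F=\langle\delta,G\delta\rangle$, and let $\mu$ be the spectral measure of $\delta$. The Schur complement formula gives
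$$G\delta=F\,w(z),\qquad 1/F=V_o-k(z),\tag{3}$$
where $w$ and $k$ depend only on $\hat\omega$.

We use three standard facts [AW, Ja].

- *Spectral averaging.* If $Z(\hat\omega)$ is a Lebesgue null set, then $\mu(Z(\hat\omega))=0$ almost surely.
- Resolvent matrix elements have finite boundary values Lebesgue-a.e., and those of $F$ are nonzero a.e.
- For bounded $f$ and $\mu$-a.e. $E$, the ratio of the Poisson integrals of $f\mu$ and $\mu$ at $E+i\eta$ tends to $f(E)$ as $\eta\downarrow0$. Also $\|G(E+i\eta)\delta\|\to\infty$ for $\mu$-a.e. $E$.

Call $A\in\mathcal M$ *local* if $A\delta$ has fixed finite support and is a bounded function of finitely many site variables. Every such function defines a local operator by covariance, so local operators are $\|\cdot\|_2$-dense. Changing finitely many site variables changes a local operator by a finite-rank operator.

For $D\in\mathcal M$, cyclicity of $\tau$ and the identity $\frac\eta\pi\int GG^*\,dE=1$ give
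$$\frac\eta\pi\int\mathbb E\|DG(E\pm i\eta)\delta\|^2\,dE=\|D\|_2^2 .\tag{4}$$

### Proof of Theorem 2(a)

Let $\mathcal K$ be the cyclic subspace of $\delta$. By (3), it depends only on $\hat\omega$, and so does $H|_{\mathcal K^\perp}$. Let $\varphi(\hat\omega)$ be the projection of some $\delta_x$ onto $\mathcal K^\perp$. It suffices to show that the complex measure $\langle\varphi,B\,1_{dE}(H)\delta\rangle$ vanishes. Indeed, $B$ then preserves $\mathcal K$, on which $H$ has simple spectrum.

This measure is absolutely continuous with respect to both $\mu$ and the spectral measure of $\varphi$. The singular part of the latter is carried by a null set depending only on $\hat\omega$. By spectral averaging, our measure therefore has a Lebesgue density $m(E)$. (This step follows [Si2, JL1].) The density vanishes a.e. on the set where $\operatorname{Im}k(E+i0)=0$, because the density of $\mu$ does.

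Resample the variable at $o$, and mark the resulting objects with primes. For either choice of $z=E\pm i\eta$, the Poisson integral of $m$ is
$$m_\eta(E)=\tfrac\eta\pi\langle G\varphi,BG\delta\rangle .$$
We have $G'\varphi=G\varphi$ and $F'G\delta=FG'\delta$. Hence, for local $A$,
$$
\begin{aligned}
F'm_\eta-Fm'_\eta={}&F'\tfrac\eta\pi\langle G\varphi,(B-A)G\delta\rangle-F\tfrac\eta\pi\langle G'\varphi,(B'-A')G'\delta\rangle\\
&+F'\tfrac\eta\pi\langle G\varphi,(A-A')G\delta\rangle .
\end{aligned}
$$
Since $A-A'$ has finite rank, the last term tends to zero for a.e. $E$. Cauchy–Schwarz, (4) and Fatou's lemma give
$$\mathbb E\int\frac{|F'_\pm m-F_\pm m'|}{|F_\pm|+|F'_\pm|}\,dE\le2\|B-A\|_2 ,$$
where the subscripts denote boundary values. The right side can be made arbitrarily small. By (3),
$$(V_o-k_\pm)\,m=(V'_o-k_\pm)\,m'\qquad\text{a.e., for both signs.}$$
Where $\operatorname{Im}k_+\neq0$, subtracting the two equations gives $m=m'$. It follows that $(V_o-V_o')m=0$. Since $V_o\ne V_o'$ almost surely, $m=0$. ∎

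### Proof of Theorem 3

Let $X_1$ be a coordinate operator, and put $J=i[H_0,X_1]\in\mathcal M$. Then
$$t^{-1}e^{itH}X_1e^{-itH}\delta=t^{-1}\int_0^te^{irH}Je^{-irH}\,dr\ \delta .$$
By the mean ergodic theorem, these time averages converge in $\|\cdot\|_2$ to a self-adjoint $B\in\mathcal M$ commuting with $H$. It is the projection of $J$ onto the kernel of the Liouvillian, and it is also the limit as $t\to-\infty$.

Since $H$ is real and $J$ is imaginary, $B\delta$ has imaginary entries. By Theorem 2(a), $B\delta=b_\omega(H)\delta$ with $b_\omega$ real, so $B\delta$ has real entries. Thus $B=0$. ∎

### Proof of Theorem 2(b)

By the spectral theorem, we may assume that $B$ is a projection. Then $b_\omega$ takes values in $\{0,1\}$. Let $\mu_j$ be the continuous part of $\mu$ restricted to $\{b_\omega=j\}$. It suffices to prove
$$\mathbb E\mu_0\perp\mathbb E\mu_1.\tag{5}$$
Indeed, a set $S$ separating these measures gives $BP_c\delta=1_S(H)P_c\delta$, and covariance finishes the proof.

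**Upper bound.** Put $u=G(E+i\eta)\delta/\|G(E+i\eta)\delta\|$. We claim that for $D\in\mathcal M$,
$$\mathbb E\int\|Du\|^2\,\mu(dE)\le C\|D\|_2^2,\tag{6}$$
uniformly in $\eta$. Partition $\mathbb R$ into intervals $\iota$ of length $\eta$. On $\iota$ we have $\|G\delta\|^2\ge\mu(\iota)/2\eta^2$. The integral over $\iota$ is thus at most $2\eta^2\sup_\iota\|DG\delta\|^2$. By subharmonicity on discs of radius $\eta/2$, the sum over $\iota$ is at most
$$C\int_{\eta/2}^{3\eta/2}\!\int\|DG(E+iy)\delta\|^2\,dE\,dy .$$
Now (4) gives (6).

By spectral averaging, the marginal of $\mathbb P(d\omega)\mu_j(dE)$ on $(\hat\omega,E)$ has the form $p_j(\hat\omega,E)\,\mathbb P(d\hat\omega)\,dE$. Fix a finite $\Lambda\subset\Gamma\setminus\{o\}$ and a local $A$. Let $A^\circ$ be $A$ with the variables in $\Lambda\cup\{o\}$ frozen at fixed values. By (3), $u$ depends on the variable at $o$ only through a phase. We claim that
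$$\limsup_{\eta\downarrow0}\sum_{j=0,1}\mathbb E\int p_j\,\|(A^\circ-j)u\|^2\,dE\le C\|A-B\|_2^2 .\tag{7}$$

Write $A^\circ-j=(A^\circ-A)+(A-B)+(B-j)$. The middle term is controlled by (6). The last term tends to zero $\mu_j$-a.e., by the statement on Poisson integrals.

For the first term, note that $\mu_j$-a.e. $E$ is not an eigenvalue and satisfies $\|G\delta\|\to\infty$. Testing against the dense range of $H-E$ shows that $u\to0$ weakly. Since $A^\circ-A$ has finite rank, $(A^\circ-A)u\to0$. Bounded convergence proves (7).

**Lower bound.** Fix $E$ and the variables outside $\Lambda\cup\{o\}$, and put $v=(V_x)_{x\in\Lambda}$. Let $G_v$ be the resolvent with these potentials and with $V_o=0$. By the rank-one formula,
$$\det(1+vG_0|_\Lambda)\,G_v\delta=\sum_{S\subset\Lambda}v^Sc_S,\qquad v^S=\prod_{x\in S}v_x,$$
with vectors $c_S$ independent of $v$. This vector is a nonzero multiple of $u$. Normalize so that $\sum_S\|c_S\|^2=1$. Its squared norm is then at most $\prod_x(1+v_x^2)$.

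Let $\mathbb E_\Lambda$ average over the variables in $\Lambda$. Let $\gamma_j$ be the least eigenvalue of the Gram matrix
$$\Big(\mathbb E_\Lambda\Big[p_j\,v^Sv^{S'}\prod_x(1+v_x^2)^{-1}\Big]\Big)_{S,S'} .$$
It does not depend on $\eta$ or $A$. It is positive whenever $\mathbb E_\Lambda p_j>0$, because a nonzero polynomial vanishes only on a null set. Moreover,
$$\sum_j\mathbb E_\Lambda\big[p_j\|(A^\circ-j)u\|^2\big]\ge\sum_j\gamma_j\sum_S\|(A^\circ-j)c_S\|^2\ge\tfrac12\min(\gamma_0,\gamma_1).$$

Letting $A\to B$ in (7), we obtain $(\mathbb E_\Lambda p_0)(\mathbb E_\Lambda p_1)=0$ a.e. Now let $\Lambda\uparrow\Gamma\setminus\{o\}$. Reverse martingale convergence and Kolmogorov's zero-one law give $(\mathbb Ep_0)(\mathbb Ep_1)=0$ for a.e. $E$. This is (5). ∎

## 3. Proof of Theorem 1

We drop the index on $U_\varepsilon$, and abbreviate $f(s,H(s))$ to $f(H)$. For $D\in L^1([0,1];L^2(\mathcal M))$, define the seminorm
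$$[D]=\limsup_{\varepsilon\to0}\ \sup_s\Big\|\int_0^sU(r)^*D(r)U(r)\,dr\Big\|_2\ \le\int_0^1\|D\|_2\,ds .$$
If $h=h(\varepsilon)\to0$, then
$$[D]\le\limsup_{\varepsilon\to0}\int_0^{1-h}\Big\|\frac1h\int_0^hU(s+r,s)^*D(s)U(s+r,s)\,dr\Big\|_2ds.\tag{8}$$
To see this, shift the integration variable by $r\le h$, use continuity of translations in $L^1$, and average over $r$. The same inequality holds along any sequence $\varepsilon\to0$.

Let $\hat D(s)$ be the orthogonal projection of $D(s)$ onto the operators commuting with $H(s)$. Take $h=T\varepsilon$ in (8). Then $U(s+\varepsilon t,s)\to e^{-itH(s)}$ in norm for $t\le T$. Letting $T\to\infty$, the mean ergodic theorem gives $[D]\le\int\|\hat D\|_2\,ds$. In particular,
$$[D-\hat D]=0.\tag{9}$$

Put $W(s)=H'(s)$. Define the bounded *mean level velocity* $\bar v$ by
$$\tau\big(f(H(s))W(s)\big)=\int f(E)\,\bar v(s,E)\,n(s,E)\,dE .$$
For polynomials $f$ we have $\partial_s\tau(f(H(s)))=\tau(f'(H(s))W(s))$. Hence $\partial_sN=-\bar vn$ as distributions, and $N$ is Lipschitz.

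Take $\phi\in C^1[0,1]$ with $\phi'$ supported in $I$, and put $g=\phi\circ N$ and $\chi=\phi'(N)n$. Then $\nabla g=(-\bar v\chi,\chi)$. On a rectangle containing the spectra, choose polynomials $g_k\to g$ uniformly, with $\nabla g_k\to\nabla g$ boundedly a.e.

The derivative of $U^*g_k(H)U$ is $U^*D_kU$, where $D_k=\frac d{ds}g_k(s,H(s))$. Its projection is
$$\hat D_k=(\partial_sg_k)(H)+\hat W\,(\partial_Eg_k)(H).$$
Using (9) and letting $k\to\infty$, we obtain
$$\limsup_{\varepsilon\to0}\sup_s\big\|U(s)^*g(s,H(s))U(s)-g(0,H(0))\big\|_2\le\big[(\hat W-\bar v(H))\chi(H)\big].\tag{10}$$

We show that the right side vanishes. This implies (2): such functions $\phi$ approximate $1_{[0,\nu]}$ in $L^2[0,1]$, and $N(s,H(s))$ is uniformly distributed for every $s$.

**The part outside $\mathcal O$.** Let $\chi_1=\chi1_{\mathcal O^c}$. By hypothesis, $\chi_1(H)=P_c\chi_1(H)$ for a.e. $s$. By Theorem 2(b), $\hat W\chi_1(H)$ is a deterministic function of $H$. Testing against functions of $H$ identifies it as $\bar v(H)\chi_1(H)$. So $\chi_1$ contributes nothing to (10). This completes the proof in the case of continuous spectrum.

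**The part inside $\mathcal O$.** Put
$$L=\log(1/\varepsilon),\qquad\kappa=L^{-d},\qquad A_T(s)=\frac1T\int_0^TU(s+\kappa t,s)^*\,\hat W(s)\,U(s+\kappa t,s)\,dt .$$

**Proposition 4.** Let $\mathcal R\subset\mathcal O$ be a compact rectangle near which (1) holds uniformly. Every sequence $\varepsilon\to0$ has a subsequence along which, for integer $T$,
$$\lim_{T\to\infty}\limsup_{\varepsilon\to0}\iint_{\mathcal R}\kappa^{-1}\big\|(A_T(s)-\bar v(s,E))\,1_{[E,E+\kappa]}(H(s))\big\|_2^2\,ds\,dE=0 .$$

Assume this for now. By density and linearity, it suffices to treat continuous $\chi$ supported in the interior of such a rectangle. Choose a sequence realizing the seminorm in (10), and pass to the subsequence of Proposition 4. Apply (8) with $h=T\kappa$.

Conjugation by $U(s+\kappa t,s)$ changes $H(s)$ by $O(T\kappa)$ in norm. It therefore changes each bounded Borel function of $H(s)$ by $o(1)$ in $\|\cdot\|_2$. So the average in (8) equals $(A_T-\bar v(H))\chi(H)+o(1)$.

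For $B\in\mathcal M$ and small $\kappa$,
$$\|B\chi(H)\|_2^2\le C\int_{\{E:(s,E)\in\mathcal R\}}\kappa^{-1}\|B1_{[E,E+\kappa]}(H)\|_2^2\,dE .$$
Apply this with $B=A_T-\bar v(H)$. Replacing $\bar v(H)$ by $\bar v(s,E)$ on the right costs $o(1)$, by continuity of translations in $L^2$. Proposition 4 now shows that the right side of (10) vanishes. ∎

The rest of the paper proves Proposition 4.

## 4. A walk on Poisson lines

Let $m\neq0$ be a finite, compactly supported measure on $\mathbb R$, with normalized mean $\bar v$. Let $\Xi$ be a Poisson process of points $(x,a,v)\in\mathbb R^d\times\mathbb R\times\mathbb R$ with intensity $dx\,da\,m(dv)$. We view each point as the line $t\mapsto a+vt$, located at $x$.

Let $\sim$ be a random relation on $\mathbb R^d$, independent of $\Xi$ and translation invariant in law. Assume that it is open, symmetric and reflexive, and that its range is bounded by a constant. Call two lines *adjacent* if their locations are related. A *trajectory* follows a line, and switches lines whenever it meets an adjacent one.

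Trajectories are defined for all real times. Indeed, almost surely no three lines meet at a point. Consider chains of $k$ further distinct lines starting from a given line, in which consecutive lines are adjacent and cross during a fixed time interval of length $h$. Their expected number is at most $(Ch)^k$. Taking $h$ small excludes an accumulation of switches.

**Lemma 5.** Almost surely, every trajectory $\gamma$ satisfies $\gamma(t)/t\to\bar v$ as $t\to\pm\infty$.

The proof is a local modification argument in the spirit of Burton–Keane [BK].

*Proof.* We may assume that $m$ is not a point mass. Let $v_+=\max\operatorname{supp}m$.

*Asymptotic slopes.* Following the trajectories for time $t$ gives a translation-equivariant bijection of the lines. The law of $\Xi$ is invariant under time shifts. Palm measures are invariant under equivariant bijections [HL], so the configuration seen from a typical trajectory is stationary in time.

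By Birkhoff's theorem, every trajectory has an asymptotic slope $u$, which is the same at $+\infty$ and $-\infty$. If $v$ is the initial slope, then under the Palm measure
$$\mathbb Eu=\bar v,\qquad\mathbb E[uv]=\mathbb E[u^2].\tag{11}$$
Also $u<v_+$. On the invariant event $\{u=v_+\}$, the slope would equal $v_+$ at almost all times, whereas every line of slope $v_+$ meets slower adjacent lines.

*A test line.* Fix $(x,a)$ and consider the line $\ell=(x,a,v_+)$, without adding it to $\Xi$. It meets adjacent lines at a discrete set of times, unbounded in both directions. Let $t_1<t_2$ be consecutive such times, and let $\gamma_1,\gamma_2$ be the trajectories met.

The function $\gamma_1-\ell$ is nonincreasing. Its slope is strictly negative near $t_1$, and its asymptotic slope is strictly negative. The same holds for $\gamma_2-\ell$ at $t_2$. So for some random $c>0$,
$$\gamma_1(t)-\ell(t)\ge c(t_1-t)\quad(t\le t_1),\qquad\ell(t)-\gamma_2(t)\ge c(t-t_2)\quad(t\ge t_2).$$

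Now insert $\ell'=(x,a,v')$, with $v'\le v_+$ sufficiently close to $v_+$. The two corresponding crossings are still consecutive on $\ell'$. By the displayed bounds, $\ell'$ meets neither the earlier part of $\gamma_1$ nor the later part of $\gamma_2$. These two parts, joined by a segment of $\ell'$, form a trajectory of $\Xi\cup\{\ell'\}$.

By the Mecke equation [LP] and stationarity, for $m$-a.e. $v'$ all trajectories of $\Xi\cup\{\ell'\}$ have equal slopes at $\pm\infty$. Hence $\gamma_1$ and $\gamma_2$ have the same asymptotic slope. So all trajectories met by $\ell$ on adjacent lines have a common asymptotic slope $f(x,a)$.

*Conclusion.* Translation of the time-energy plane along $\ell$ preserves $f(x,a)$. It fixes the lines of slope $v_+$, and it is mixing on the Poisson process of slower lines. Therefore $f(x,a)$ is determined by $\sim$ and the lines of slope $v_+$.

Add a Palm line $(x,a,v)$ to $\Xi$, and let $u$ be the asymptotic slope of the trajectory occupying it at time $0$. If $v=v_+$, the construction above gives $u=f(x,a)$. If $v<v_+$, the insertion does not change $f$. The Mecke equation and translation along the test lines then give $u=f(x',a)$ for a.e. $(x,v)$ and a.e. $x'\sim x$.

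The second statement shows that $f(\cdot,a)$ is a.e. locally constant, hence a.e. constant. So in both cases $u$ equals a quantity independent of the inserted slope $v$. By (11), $\mathbb Eu^2=\bar v^2$, and hence $u=\bar v$. ∎

## 5. The localized phase: static estimates

Choose $(s_0,E_0)$ uniformly in $\mathcal R$, independently of the disorder. Operators without a time argument are evaluated at $s_0$. "With high probability" means with probability tending to one as $L\to\infty$. Put
$$\Lambda_R=[-RL,RL]^d\cap\mathbb Z^d\quad(R\in\mathbb N),\qquad h_\Lambda(t)=\kappa^{-1}\big(H_\Lambda(s_0+\kappa t)-E_0\big).$$

Let $J$ be a small open neighbourhood of the energy side of $\mathcal R$. We use the following known results [AW, ASFH, Mi, Si2]. They hold uniformly for $s$ near the time side of $\mathcal R$.

- **Wegner and Minami.** For an interval $\iota$, we have $\mathbb E\langle\delta_x,1_\iota(H_\Lambda)\delta_x\rangle\le C|\iota|$. The probability of two or more eigenvalues in $\iota$ is at most $C|\Lambda|^2|\iota|^2$.
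- **A priori bound.** $\mathbb E|G_\Lambda(x,y;z)|^{1/2}\le C$ for every $\Lambda\subset\mathbb Z^d$. Real $z$ is allowed for finite $\Lambda$.
- **Localization.** For $\Lambda$ a box or $\mathbb Z^d$, the spectrum in $J$ is almost surely pure point and simple. Summing over normalized eigenfunctions with energy in $J$,
$$Q_\Lambda(x,y):=\sum_\varphi|\varphi(x)\varphi(y)|,\qquad\mathbb EQ_\Lambda(x,y)\le Ce^{-c\,d_\Lambda(x,y)}.\tag{12}$$

### 5.1 Levels

To a real normalized eigenfunction $\varphi$ of $H_\Lambda$ with energy $E\in J$, attach the marks
$$a=(E-E_0)/\kappa,\qquad v=\langle\varphi,W\varphi\rangle,\qquad\alpha=\|\varphi\|_\infty .$$
Let $\xi_\Lambda$ be the measure which, for each $\varphi$ and each site $x$, puts mass $|\varphi(x)|^2$ at $(x/L,a,v,\alpha)$.

For $\Lambda=\mathbb Z^d$, disintegrate the expected distribution of $(E,v,\alpha)$ under the weights $|\varphi(0)|^2$ as $dE\,m_{s_0,E}(dv\,d\alpha)$. Put $m=m_{s_0,E_0}$. It has mass $n(s_0,E_0)$ and mean velocity $\bar v(s_0,E_0)$, and it is carried by $\{\alpha>0\}$.

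**Lemma 6.** For a.e. $(s_0,E_0)$, the measures $\xi_{\mathbb Z^d}$ and $\xi_{\Lambda_R}$ converge jointly in law, in the vague topology. The limits are a Poisson process $\Xi$ of intensity $dx\,da\,m$ and its restrictions to $x\in[-R,R]^d$.

*Proof.* We follow Minami's block method [Mi], keeping track of the marks. Tile $\mathbb Z^d$ by blocks $B$ of side $\lfloor\log^3L\rfloor$, and put $b=\log^2L$. Let $F(a,v,\alpha)$ be Lipschitz and supported in $|a|\le M$, and set
$$F_x^\Lambda=\sum_\varphi|\varphi(x)|^2F(a,v,\alpha).$$
We claim that if $x\in B\subset\Lambda$ and $\operatorname{dist}(x,\partial B)>b$, then
$$\mathbb E|F_x^\Lambda-F_x^B|=o(\kappa).\tag{13}$$

Put $\eta=e^{-c'b}$ with $c'$ small. This is smaller than every power of $\kappa$. By Minami's estimate and (12), the following hold outside an event of probability $o(\kappa)$:

- $H_B$ has at most one eigenfunction $\psi$ with $|a|\le M+2$;
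- $\sum_{|y-x|\ge b}Q(x,y)\le\eta$ for both $B$ and $\Lambda$.

Call an eigenfunction *confined* if its norm on $\{|y-x|\ge b\}$ is at most $\eta^{1/2}$. The unconfined ones have total weight at most $\eta^{1/2}$ at $x$. A confined eigenfunction of either operator, cut to $B$, is an approximate eigenfunction of the other, with error $O(\eta^{1/2})$.

Suppose $H_\Lambda$ has a confined eigenfunction with $|a|\le M+1$. Then $\psi$ exists, and this eigenfunction lies within $O(\eta^{1/2}/\kappa)$ of $\pm\psi$. It is unique by orthogonality, so $F_x^\Lambda-F_x^B=o(\kappa)$.

Suppose it has none. Then the spectral weight of $\delta_x$ for $H_\Lambda$ on $|a|\le M+1$ is at most $\eta^{1/2}$. A confined $\psi$ with $|a|\le M$ lies within $O(\eta^{1/2}/\kappa)$ of that spectral subspace. So $F_x^\Lambda$ and $F_x^B$ are both $o(\kappa)$. This proves (13).

The sites not covered by (13) form a fraction $o(1)$ of $\Lambda_R$, and each contributes $O(\kappa)$ by Wegner's estimate. Hence, on test functions, $\xi_{\mathbb Z^d}$ differs from $\sum_B\xi_B$ by $o(1)$ in mean. The same holds for $\xi_{\Lambda_R}$ and the restriction of $\sum_B\xi_B$ to the cube.

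The measures $\xi_B$ are independent. A block has one level with $|a|\le M$ with probability $O(|B|\kappa)$, and more than one with probability $O(|B|^2\kappa^2)$. By Lebesgue differentiation, $\kappa^{-1}\mathbb EF_x^{\mathbb Z^d}\to\int F\,da\,dm$. The Poisson limit theorem for independent rare events completes the proof. ∎

### 5.2 Tunnelling exponents

Put $z_L=E_0+ie^{-3L}$. Define
$$Y_L(x,y)=-L^{-1}\log|G_{\mathbb Z^d}(Lx,Ly;z_L)|$$
on $L^{-1}\mathbb Z^{2d}$, and interpolate multilinearly.

**Lemma 7.** The fields $Y_L$ are tight for locally uniform convergence. Let $(m,\Xi,Y)$ be a joint subsequential limit. Given $m$, the field $Y$ is translation invariant in law and independent of $\Xi$. Almost surely, $Y$ is symmetric, $Y(x,x)=0$, $Y(x,y)\ge c|x-y|$, and the set $\{Y=1/2\}$ is Lebesgue null.

*Proof. A polynomial estimate.* Let $p\ne0$ be affine in each of $k$ site potentials, and let $\|p\|$ be the largest modulus of its coefficients. Then
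$$\big\|\log(|p(V)|/\|p\|)\big\|_{L^q(\mathbb P)}\le C_qk\qquad(1\le q<\infty).\tag{14}$$
To prove this, substitute the variables one at a time. Each substitution multiplies the largest coefficient by a factor which is bounded above, and which is less than $r$ with probability at most $Cr$. Now sum the logarithms.

*Tightness.* Let $y,y'$ be neighbours, and let $B$ consist of $y,y'$ and their neighbours. By the Schur formula,
$$G(x,\cdot)|_B=f\,(S+V_B)^{-1},$$
with $f$ and $S$ independent of $V_B$. The row vector $f$ equals $\delta_x$ if $x\in B$, and otherwise vanishes at $y$ and $y'$. The off-diagonal entries of $S$ in the rows and columns $y,y'$ are those of $\theta\Delta$. By the a priori bound, $\log(1+\|S\|)$ has bounded moments of all orders.

For $u\in\{y,y'\}$, consider the multi-affine polynomial $p_u=(f\operatorname{adj}(S+V_B))_u$. We have
$$c\|f\|_\infty\le\|p_u\|\le C(1+\|S\|)^{|B|}\|f\|_\infty .$$
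For the lower bound, choose a site $w$ maximizing $|f_w|$. Take a shortest path $\pi$ from $w$ to $u$ whose other vertices lie in $\{y,y'\}$. The coefficient of $\prod_{w'\in B\setminus\pi}V_{w'}$ in $p_u$ is $\pm\theta^{|\pi|-1}f_w$.

Starting from $G(x,x)\neq0$, this shows inductively that $G(x,y)\neq0$ almost surely. Since $G(x,y)/G(x,y')=p_y/p_{y'}$, (14) gives
$$\mathbb E\big|\log|G(x,y)/G(x,y')|\big|^q\le C_q .$$
Also, $|G(x,x)|^{\pm1/2}$ have bounded means, by (3) and the a priori bound.

By symmetry of $G$, the fields $Y_L$ are therefore bounded in $L^q(\mathbb P;W^{1,q}_{\rm loc})$ for every $q$. Taking $q>2d$ gives tightness, and $Y\in W^{1,q}_{\rm loc}$ almost surely. Translation invariance, symmetry and $Y(x,x)=0$ follow at once, and (1) gives the lower bound on $Y$.

*The level set.* Apply the geometric resolvent identity in the box of radius $\rho L$ around $Ly$, and use (1) in that box. In the limit,
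$$Y(x,y)\ge c\rho+\min_{|y'-y|_\infty=\rho}Y(x,y'),\qquad0<\rho<|x-y|_\infty .$$
Thus $\nabla Y\neq0$ at every off-diagonal point of differentiability. A function in $W^{1,q}_{\rm loc}(\mathbb R^{2d})$ with $q>2d$ is differentiable a.e., and its gradient vanishes a.e. on each level set [EG]. So $\{Y=1/2\}$ is null.

*Independence.* Fix $(s_0,E_0)$, $R$ and $M$. Call a block of Lemma 6 *resonant* if it meets $\Lambda_R$ and has a level with $|a|\le M$. The number of resonant blocks is tight. Replace the variables in these blocks by independent copies.

With high probability, none of the new blocks is resonant. Conditional on that event, the new configuration is independent of the original resonant blocks and their contents. Indeed, each block meeting $\Lambda_R$ then has the law conditioned on non-resonance, whether or not it was replaced.

This replacement changes each $Y_L(x,y)$ by $o(1)$ in probability. To see this, note that $G(x,y)$ is a ratio of multi-affine polynomials in any finite set of potentials. By (14), resampling $k$ prescribed blocks changes $\log|G(x,y)|$ by more than $\sqrt L$ with probability at most
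$$\big(C_qk\log^{3d}L/\sqrt L\big)^q .$$
For large $q$, this beats the $O(L^{dk})$ choices of blocks. So $Y_L$ is asymptotically independent of $\sum_B\xi_B$. The limiting Poisson law depends only on $m$, and continuously, so conditional independence passes to the limit. ∎

### 5.3 Estimates along the path

Let $\Lambda=\Lambda_R$. Let $q(t)$ be the maximum of $Q_\Lambda(x,y)$, at time $s_0+\kappa t$, over pairs with $d_\Lambda(x,y)\ge rL$. The constant $r$ is fixed in the next lemma.

For $x\ne y$ in $\Lambda$, let $K(t,\zeta)$ be the inverse of the $2\times2$ compression of $(h_\Lambda(t)-\zeta)^{-1}$ to $\{x,y\}$. It is a symmetric matrix of rational functions.

**Lemma 8.** Fix $r$ sufficiently large. For all $R,T,M\in\mathbb N$, the following hold with high probability, simultaneously for all $x\neq y$ in $\Lambda$.

(i) $q(0)+\int_0^Tq(t)\,dt\le e^{-2L}$.

(ii) $L^{-C}\le|K_{12}(0,0)/G_\Lambda(x,y;E_0)|\le L^C$. Moreover, if $\operatorname{dist}(x,\partial\Lambda)\ge rL$, then
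$$|G_\Lambda(x,y;E_0)-G_{\mathbb Z^d}(x,y;z_L)|\le e^{-2L}.$$

(iii) Suppose that $K$ is regular at $(t,\zeta)\in[-M,M]^2$, that $K_{11}=K_{22}=0$ there, and that the Jacobian determinant of $(K_{11},K_{22})$ there has modulus at most $M$. Then
$$\big|\log|K_{12}(t,\zeta)/K_{12}(0,0)|\big|\le\sqrt L .\tag{15}$$

*Proof.* Part (i) follows from (12) and Markov's inequality.

For (ii), the a priori bound and a union bound show that, with high probability, the following are at most $L^C$: all entries of $G_\Lambda(E_0)$, all entries of every $G_{\Lambda\setminus\{x,y\}}(E_0)$, and the entries of $G_{\mathbb Z^d}(z_L)$ on $\Lambda_{R+1}$. By the Schur formula, $K(0,0)$ and its inverse then have norm at most $L^C$. This gives the first claim. The second follows from the geometric resolvent identity and (1).

For (iii), the Schur formula gives
$$K=\kappa^{-1}\lambda(s_0+\kappa t)\big[\operatorname{diag}(\omega_x,\omega_y)-Z(t,\zeta)\big],$$
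where $Z$ does not depend on $\omega_x,\omega_y$. As a function of $(s,E)=(s_0+\kappa t,E_0+\kappa\zeta)$, the entry $K_{12}$ is a ratio of polynomials of degree at most $C|\Lambda|$. It is not identically zero, as its expansion at large $E$ shows.

On a bounded interval, uniformly in $w\in\mathbb C$ and $|h|\le M\kappa$,
$$\int\big|\log|u+h-w|-\log|u-w|\big|\,du\le C\kappa\log(1/\kappa).$$
Factor the polynomials in one variable at a time, and average over $(s_0,E_0)$. For fixed $(t,\zeta)$, (15) then fails with probability at most
$$C|\Lambda|\kappa\log(1/\kappa)/\sqrt L=o(1).$$
So the set $\mathcal B\subset[-M,M]^2$ on which (15) fails has expected area $o(1)$. It does not depend on $\omega_x,\omega_y$.

A violation of (iii) places $(\omega_x,\omega_y)$ in the image, under $(Z_{11},Z_{22})$, of the part of $\mathcal B$ where this map has Jacobian at most $CM\kappa^2$. By the area formula, this has probability at most $CM\kappa^2\,\mathbb E|\mathcal B|=o(\kappa^2)$. There are $O(\kappa^{-2})$ pairs $x,y$. ∎

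## 6. The localized phase: dynamics

Pass to a subsequence along which $m$, the measures of Lemma 6 and $Y_L$ converge jointly in law. By Skorokhod's theorem, we may couple the models for different $L$ so that this convergence is almost sure. After passing to a further subsequence, all events of Lemma 8 hold eventually, almost surely.

Define
$$x\sim y\iff Y(x,y)<\tfrac12 .$$
By Lemma 7, Section 4 applies conditionally on $m$, unless $m=0$ and $\Xi$ is empty. Almost surely, no pair of points of $\Xi$ has $Y=1/2$, and no two lines cross at an integer time. We take $r$ larger than the range of $\sim$. Fix a realization with these properties.

The points $(x_j,a_j,v_j,\alpha_j)$ of $\Xi$ have distinct locations and distinct $a_j$. Each eigenfunction of $H_{\Lambda_R}$ contributes mass one to $\xi_{\Lambda_R}$. So, in bounded $a$-windows, the points located in $[-R,R]^d$ correspond bijectively to eigenfunctions $\varphi_j$ of $H_{\Lambda_R}$. Their marks converge, and $|\varphi_j|^2$ concentrates within $o(L)$ of $Lx_j$.

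Call $j$ *deep* if $x_j$ lies in the cube at distance more than $3r$ from its boundary. For deep $j$, Lemma 8(i) shows that $\varphi_j$, extended by zero, satisfies
$$\|(h_{\Lambda'}(0)-a_j)\varphi_j\|\to0\tag{16}$$
for every larger box $\Lambda'$ and for $\Lambda'=\mathbb Z^d$. Hence $\varphi_j$ is independent of the cube, up to sign and $o(1)$. Moreover,
$$\hat W\varphi_j=v_j\varphi_j+o(1).\tag{17}$$
Indeed, $\hat W$ multiplies each infinite-volume eigenfunction with energy in $J$ by its mark $v$, because that spectrum is simple. For any $\eta>0$, the eigenfunctions with $|a-a_j|\le1$ and $|v-v_j|\ge\eta$ have total mass $o(1)$ on a small macroscopic ball around $Lx_j$, since $\xi_{\mathbb Z^d}\to\Xi$. Together with (16), this proves (17).

**Lemma 9.** Let $j(t)$ be the line occupied at time $t$ by the trajectory starting on line $j$. For all but finitely many $t\in[0,T]$,
$$U(s_0+\kappa t,s_0)\varphi_j=(\text{phase})\,\varphi_{j(t)}+o(1).$$

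*Proof.* After removing a scalar phase, the Schrödinger equation becomes
$$i\hbar\,\partial_t\psi=h_{\mathbb Z^d}(t)\psi,\qquad\hbar=\varepsilon\kappa^{-2}=e^{-L+o(L)}.$$

Each point $(t_*,\zeta_*)$ of the trajectory lies on one or two lines. Choose a cube in which these lines are deep. For $t$ in a small interval around $t_*$, a fixed circle around $\zeta_*$ separates them from all other lines of that cube. Finitely many such intervals cover $[0,T]$, so it suffices to treat one of them.

We treat the case of two lines $j,k$. For one line, Steps 1 and 2 suffice. Write $h=h_{\Lambda_R}$.

**Step 1: the effective matrix.** Let $W_{\rm d}$ be the diagonal part of $W|_{\Lambda_R}$ in an eigenbasis of $h(0)$. Put
$$h^0(t)=h(0)+tW_{\rm d},\qquad R^0=(h^0(t)-\zeta)^{-1}.$$
The difference $h-h^0=t(W-W_{\rm d})+O(\kappa)$ is bounded. Its compression to any bounded spectral window of $h(0)$ tends to zero, because the eigenfunctions in that window concentrate at distinct locations. Outside a large window, $R^0$ is small. Hence $\|R^0(h-h^0)R^0\|\to0$.

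In particular, $\|((h-h^0)R^0)^2\|\to0$. The Neumann series therefore converges and gives
$$\|(h(t)-\zeta)^{-1}-R^0\|\to0.\tag{18}$$
This holds locally uniformly for complex $(t,\zeta)$ away from the limiting lines.

Let $\Pi(t)$ be the Riesz projection of $h(t)$ for the chosen circle. By (18) and Cauchy's estimates, $\Pi(t)$ differs from the projection onto $\varphi_j,\varphi_k$ by $o(1)$, together with all derivatives. Parallel transport, $\Phi'=\Pi'\Phi$, gives real isometries $\Phi(t):\mathbb C^2\to\operatorname{ran}\Pi(t)$ with $\Phi-(\varphi_j,\varphi_k)\to0$. Again with all derivatives,
$$\mathsf h(t):=\Phi^*h\Phi\longrightarrow\operatorname{diag}(a_j+v_jt,\ a_k+v_kt).\tag{19}$$

**Step 2: reduction of the infinite-volume dynamics.** Define
$$S=\frac1{2\pi i}\oint(h-\zeta)^{-1}(1-\Pi)\,\Pi'\Phi\,(\zeta-\mathsf h)^{-1}\,d\zeta .$$
Then $S$ and $S'$ are bounded, and $hS-S\mathsf h=\Pi'\Phi$. If $i\hbar c'=\mathsf hc$, it follows that
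$$(i\hbar\partial_t-h)(\Phi+i\hbar S)c=-\hbar^2S'c .$$
Extend this approximate solution by zero, and let $1_\partial$ be the indicator of the inner boundary of $\Lambda_R$. By Duhamel's formula, $\Phi c$ approximates the infinite-volume solution with error at most
$$C\hbar+C\kappa^{-1}\int\big(\hbar^{-1}\|1_\partial\Phi\|+\|1_\partial S\|\big)\,dt.\tag{20}$$

Let $x,y$ be sites maximizing $|\varphi_j|,|\varphi_k|$. With suitable signs, the matrix $\Phi_{xy}$ formed by the rows $x,y$ of $\Phi$ tends to the invertible matrix $\operatorname{diag}(\alpha_j,\alpha_k)$. So the columns of $\Phi$ are bounded linear combinations of $\Pi\delta_x$ and $\Pi\delta_y$. Their entries are therefore $O(q(t))$ at distance at least $rL$ from $\{x,y\}$.

On an eigenvector of $\mathsf h$ with eigenvalue $\zeta$, the map $S$ equals $-(h-\zeta)^{-2}(1-\Pi)h'\Phi$. Energies outside $J$ contribute $O(\kappa^2)$ to the squared resolvent. The remaining part has a kernel bounded by $CQ_{\Lambda_R}$. Thus
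$$\|1_\partial\Phi\|\le L^Cq(t),\qquad\|1_\partial S\|\le L^Cq(t)+C\kappa^2 .$$
By Lemma 8(i), the error (20) tends to zero.

**Step 3: the gap.** Let $g$ be the smallest splitting of the eigenvalues of $\mathsf h(t)$ on the interval. The compression of $(h-\zeta)^{-1}$ to $\{x,y\}$ has the form $D^{-1}+\mathcal E$, where
$$D=(\Phi_{xy}^*)^{-1}(\mathsf h-\zeta)\Phi_{xy}^{-1}$$
and $\mathcal E$ comes from $1-\Pi$.

By (18), $\mathcal E\to0$ with all derivatives near $(t_*,\zeta_*)$. Here we use that the other eigenfunctions in any bounded window tend to zero at $x$ and $y$. Consequently, in $C^1$,
$$K=D(1+\mathcal ED)^{-1}\longrightarrow\operatorname{diag}\Big(\frac{a_j+v_jt-\zeta}{\alpha_j^2},\ \frac{a_k+v_kt-\zeta}{\alpha_k^2}\Big),$$
and $\|K\|\asymp\|\mathsf h-\zeta\|$. In particular, $g\asymp\min\|K\|$ on a small real neighbourhood of $(t_*,\zeta_*)$.

Since $v_j\ne v_k$, the map $(K_{11},K_{22})$ is uniformly bi-Lipschitz there, and it has a zero $p_0$. At every point $p$ of the neighbourhood,
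$$|K_{12}(p_0)|\le|K_{12}(p)|+C|p-p_0|\le C\|K(p)\| .$$
Therefore $g\asymp|K_{12}(p_0)|$. Lemma 8(ii) and (iii) now give
$$\min\big\{1,\,-L^{-1}\log g\big\}\longrightarrow\min\{1,\,Y(x_j,x_k)\}.$$
So $g^2/\hbar\to\infty$ if the lines are adjacent, and $g^2/\hbar\to0$ if they are not.

**Step 4: passage through the crossing.** Let $b(t)$ be the traceless part of $\mathsf h(t)$, and let $t_1$ minimize $\|b\|$. By (19),
$$\|b(t)\|\ge c\,(g+|t-t_1|).$$
The usual integration by parts [Ka] bounds the transition amplitude between instantaneous eigenvectors, on any subinterval, by
$$C\hbar\Big(\sup\|b\|^{-2}+\int\|b\|^{-3}\,dt\Big).\tag{21}$$

If $g^2/\hbar\to\infty$, this bound is $O(\hbar/g^2)=o(1)$. The solution stays on the upper or the lower eigenvalue, so it switches lines.

If $g^2/\hbar\to0$, choose $\rho$ with $\rho/\sqrt\hbar\to\infty$ so slowly that $(g\rho+\rho^3)/\hbar\to0$. On $|t-t_1|\ge\rho$, the bound (21) tends to zero, and the eigenvectors are uniformly close to the coordinate vectors. On $|t-t_1|\le\rho$, replace $b(t)$ by $(t-t_1)b'(t_1)$. This costs $O((g\rho+\rho^3)/\hbar)$. The resulting evolution is diagonal in the eigenbasis of $b'(t_1)$, which tends to the coordinate basis. So the solution stays on its line.

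In both cases, the solution obeys the rule defining the trajectory. ∎

### Proof of Proposition 4

Let $\gamma_j$ be the trajectory starting on line $j$. Lemma 9 and (17) give
$$A_T\varphi_j=\frac{\gamma_j(T)-\gamma_j(0)}T\,\varphi_j+o(1).\tag{22}$$

Put $P=1_{[E_0,E_0+\kappa]}(H)$ and $\Theta=P\,1_{[0,L)^d}\,P$. Let $\mathcal J$ be the set of points of $\Xi$ with $(x_j,a_j)\in[0,1]^{d+1}$.

Since $\xi_{\mathbb Z^d}\to\Xi$, we have $\operatorname{tr}\Theta\to|\mathcal J|$. By (16), $\Theta\varphi_j=\varphi_j+o(1)$ for $j\in\mathcal J$. As $0\le\Theta\le1$, it follows that
$$\Theta-\sum_{j\in\mathcal J}|\varphi_j\rangle\langle\varphi_j|\longrightarrow0\quad\text{in trace norm.}$$
The variables $\operatorname{tr}\Theta$ are uniformly integrable, because $\mathbb E\operatorname{tr}\Theta\to\mathbb E\,n(s_0,E_0)=\mathbb E|\mathcal J|$.

By covariance, the integral in Proposition 4 equals
$$(|\mathcal R|+o(1))\ \mathbb E\operatorname{tr}\big[(A_T-\bar v)\Theta(A_T-\bar v)\big],$$
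where $\bar v=\bar v(s_0,E_0)$ is the mean velocity of $m$. By (22), this converges to
$$|\mathcal R|\ \mathbb E\sum_{j\in\mathcal J}\Big(\frac{\gamma_j(T)-\gamma_j(0)}T-\bar v\Big)^2 .$$
By Lemma 5 and dominated convergence, this tends to zero as $T\to\infty$. This proves Proposition 4, and with it Theorem 1. ∎
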